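\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand\NN{\mathbb{N}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Gg{\mathcal G}
\newcommand\Kk{\mathcal K}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Kazhdan groups and the full groups of higher-rank graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Brin--Thompson group $nV$ is the topological full group of the boundary-path groupoid of a
graph of rank $n$. We prove that $nV$ fails to have the Haagerup property for every $n\ge 2$. We
then show that every hyperbolic group whose boundary has dimension at most one embeds in $3V$. In
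particular, $3V$ contains infinite groups with Kazhdan's property~(T).
\end{abstract}

\maketitle

\section{Introduction}

Topological full groups convert \'etale groupoids into discrete groups, and they are one of the main
sources of finitely presented simple groups. It is natural to ask how much of the analytic good
behaviour of a groupoid is inherited by its full group.

For graph groupoids the answer is satisfactory. Farley \cite{Farley} proved that Thompson's group
$V$ has the Haagerup property, and Matui \cite{Matui15} extended this to the full groups of
irreducible one-sided shifts of finite type. So none of these groups has an infinite subgroup with
property~(T). The higher-rank analogues of $V$ are Brin's groups $nV$ \cite{Brin}, which are the full
groups of products of $n$ full shifts \cite{Matui16}. Renault, Sims, Williams and Yeend \cite{RSWY}
showed that boundary-path groupoids are amenable in every rank. But, as far as we know, it has
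remained open whether $nV$ has the Haagerup property for even one $n\ge2$, and whether any $nV$
contains an infinite Kazhdan group.

The earlier results leave room for either answer. Belk, Bleak and Matucci \cite{BBM} embedded each
virtually special group in some $nV$, and Salo \cite{Salo} showed that $2V$ contains all right-angled
Artin groups. These subgroups have the Haagerup property. Callard and Salo \cite{CS} found distorted
elements in $2V$, and deduced that it cannot act properly on a CAT(0) cube complex; this rules out
Farley's method, but not his conclusion. Belk, Bleak, Matucci and Zaremsky \cite{BBMZ} embedded every
hyperbolic group in a finitely presented simple group, but their targets are twisted
Brin--Thompson groups with infinitely many coordinates.

The groupoid of a graph of rank $n$ carries a
$\ZZ^n$-valued cocycle whose kernel is an increasing union of proper equivalence relations, and in
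\cite{RSWY} amenability is proved in the kernel and then transferred back. Here the kernel
supplies a locally finite subgroup of $nV$, and it is on an abelian part of this subgroup that we find
the obstruction to the Haagerup property. To transfer rigidity into the kernel, we encode
a hyperbolic group. We write its elements as paths in the graph, so that each
generator changes only a bounded initial segment and the cocycle records the change in degree.

Several ideas are borrowed. The passage from a Kazhdan quotient to the failure of the Haagerup
property is the argument of Chifan and Ioana \cite{CI}. Our nested families of sets are modelled on
those with which Buyalo, Dranishnikov and Schroeder \cite{BDS} embedded hyperbolic groups
quasi-isometrically in products of trees. Finite types go back to Cannon; see \cite{CP}. The way in
which we make a colouring definable follows \cite{CJMST}. We were also guided by the relation between
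$2V$ and reversible Turing machines \cite{BB}, and by Holt's real-time solution of the word problem
\cite{Holt}.

In Section~\ref{sec:enc} we reduce both problems to the construction of suitable encodings, and in
Section~\ref{sec:col} we develop the geometry that they require. We then prove that $nV$ does not have
the Haagerup property for any $n\ge2$ (Theorem~\ref{thm:haagerup}). We finish by showing that every
hyperbolic group with boundary of dimension at most one embeds in $3V$ (Theorem~\ref{thm:embed}). This
applies to random groups at every density below $1/2$, and so yields infinite Kazhdan subgroups. We do
not decide whether $2V$ has such subgroups, nor whether every hyperbolic group embeds in some $nV$.

\section{Background}

\subsection{Higher-rank graphs and the Brin--Thompson groups}

Let $\Lambda_n$ be the set of $n$-tuples of finite binary words under coordinatewise concatenation,
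and let $|\mu|\in\NN^n$ be the tuple of lengths of $\mu$. This is an $n$-graph with one vertex. Its
boundary-path space is $X_n=(\{0,1\}^\NN)^n$, which has a basis of cylinders $Z(\mu)=\mu X_n$. Its
boundary-path groupoid $\Gg_n$ has a basis of compact open bisections
\[
Z(\mu,\nu)=\{(\mu x,|\mu|-|\nu|,\nu x):x\in X_n\}.
\]
The middle coordinate defines the cocycle $c:\Gg_n\to\ZZ^n$. Its kernel is the increasing union of the
finite equivalence relations $R_p=\bigcup_{|\mu|=|\nu|=p}Z(\mu,\nu)$, and $\Gg_n$ is amenable
\cite[Proposition~4.2 and Corollary~4.3]{RSWY}.

The group $nV$ consists of the compact open bisections whose source and range are $X_n$. It acts
faithfully on $X_n$, and it embeds in $(n+1)V$. Any two nonempty compact open subsets of $X_n$ are the
source and range of a compact open bisection, because they can be cut into the same number of
cylinders.

\subsection{Property (T) and the Haagerup property}

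A group $\Gamma$ with finite generating set $S$ has \emph{property~(T)}, or is a \emph{Kazhdan group},
if there is a constant $C$ such that
\begin{equation}\label{eq:T}
\sup_{\gamma\in\Gamma}\|\gamma\eta-\eta\|\le C\max_{s\in S}\|s\eta-\eta\|
\end{equation}
for every vector $\eta$ in every unitary representation. A countable group has the \emph{Haagerup
property} if it has a unitary representation with almost invariant unit vectors whose matrix
coefficients vanish at infinity. This property passes to subgroups.

\subsection{Hyperbolic groups}

Let $\Gamma$ be an infinite hyperbolic group with a finite symmetric generating set $S$, and let
$d(x,y)=|x^{-1}y|$ be the word metric. The \emph{normal form} of $z\in\Gamma$ is the shortlex-least
word representing it. For $k\le|z|$, the prefix of length $k$ of this word is the normal form of an
element $z(k)$. Since triangles are thin, there is an integer $\delta\ge1$ such that
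\begin{equation}\label{eq:thin}
|x|,|y|\ge k\ \text{ and }\ d(x,y)\le|x|-k+1\quad\Longrightarrow\quad d(x(k),y(k))\le\delta .
\end{equation}

Buyalo and Lebedeva \cite{BL} proved that the linearly controlled dimension of $\partial\Gamma$, in a
visual metric, equals its topological dimension. We use their result in the following form.

\begin{theorem}[\cite{BL}]\label{thm:BL}
If $\dim\partial\Gamma\le1$, then there is a constant $C$ such that, for all small $t>0$, the boundary
is covered by two families of sets of diameter at most $Ct$ in which distinct members of the same
family are more than $t$ apart.
\end{theorem}

A torsion-free hyperbolic group of cohomological dimension two has one-dimensional boundary \cite{BM}.
With probability tending to one, a random group at density less than $1/2$ is infinite, torsion-free,
hyperbolic and of dimension two \cite{Ollivier}. At densities between $1/3$ and $1/2$ there are such
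groups with property~(T) \cite{Zuk,KK}. So \emph{infinite hyperbolic Kazhdan groups with
one-dimensional boundary exist}.

\subsection{Regular relations}

A relation on $\Gamma$ is \emph{regular} if the corresponding tuples of normal forms are recognised by
a finite automaton which reads them synchronously. A function from $\Gamma$ to a finite set is regular
if its fibres are. Hyperbolic groups are shortlex automatic, so $\Gamma$ itself is regular, as is the
relation $y=xh$ for each fixed $h$. So are the prefix relation, the shortlex order, comparison of
lengths, and congruence conditions on lengths. Every relation with a first-order definition in terms
of regular relations is regular. For all of this see \cite[Sections~1.4, 2.5 and~3.4]{Epstein}. If $f$
is a regular function, then an automaton reading a normal form can keep track of the value of $f$ at
the current prefix.

\section{Encodings of groups by paths}\label{sec:enc}

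In this section $\Gamma$ is any group with a finite symmetric generating set $S$.

\begin{dfn}\label{dfn:enc}
An \emph{encoding} of $\Gamma$ in $\Lambda_n$ is a map $z\mapsto\mu_z$ from $\Gamma$ to $\Lambda_n$ such
that the cylinders $Z(\mu_z)$ are pairwise disjoint, and such that for each $s\in S$ there is a finite
set $P_s\subseteq\Lambda_n\times\Lambda_n$ with the following properties.
\begin{enumerate}
\item The cylinders $Z(\beta)$, indexed by $(\alpha,\beta)\in P_s$, are pairwise disjoint.
\item For each $z$ there are $(\alpha,\beta)\in P_s$ and $\nu\in\Lambda_n$ with $\mu_z=\beta\nu$ and
$\mu_{zs}=\alpha\nu$.
\end{enumerate}
The encoding is \emph{complete} if $\bigcup_zZ(\mu_z)$ is dense in $X_n$.
\end{dfn}

\begin{prop}\label{prp:enc}
Suppose that $\Gamma$ has an encoding in $\Lambda_n$.
\begin{enumerate}
\item\label{it:complete} If the encoding is complete, then $\Gamma$ embeds in $nV$, and
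$\Gamma\ltimes X_n$ is isomorphic to an open subgroupoid of $\Gg_n$.
\item\label{it:T} If $\Gamma$ is an infinite Kazhdan group, then $nV$ does not have the Haagerup
property.
\end{enumerate}
\end{prop}
\begin{proof}
Let $A_s=\bigcup_{(\alpha,\beta)\in P_s}Z(\alpha,\beta)$. The source map is injective on $A_s$. So
$B_s:=A_s\cap(A_{s^{-1}})^{-1}$ is a compact open bisection, and it contains $Z(\mu_{zs},\mu_z)$ for
every $z$.

(\ref{it:complete}) The source and range of $B_s$ are closed and dense, so $B_s\in nV$. If
$\gamma=s_1\cdots s_k$, then $B_\gamma:=B_{s_k}\cdots B_{s_1}$ contains every $Z(\mu_{z\gamma},\mu_z)$. By
density it depends only on $\gamma$, so $\gamma\mapsto B_{\gamma^{-1}}$ is a homomorphism. If $B_\gamma$
meets $B_{\gamma'}$, then the source of the intersection is open, so it meets some $Z(\mu_z)$. This
forces $z\gamma=z\gamma'$. Hence the $B_\gamma$ are pairwise disjoint, which proves both assertions.

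(\ref{it:T}) By prefixing the letter $0$ to the first coordinate of all the paths involved, we may
assume that the source and range of each $B_s$ are proper subsets of $X_n$. Then $B_s$ extends to some
$h_s\in nV$. Let $t_z\in nV$ be the involution which exchanges the two cylinders obtained by appending
$0$ and $1$ to the first coordinate of $\mu_z$, and fixes all other points. The $t_z$ lie in the kernel
of $c$, they have disjoint supports, and $h_st_zh_s^{-1}=t_{zs}$. So they generate a copy of
$\bigoplus_\Gamma\ZZ/2$, and $\Gamma$ acts on its dual $\{\pm1\}^\Gamma$ by right translation.

We now argue as in \cite{CI}. Let $\pi$ be a unitary representation of $nV$, and let $\xi$ be a unit
vector moved by at most $\varepsilon$ under $t_1$ and under each $h_s$. Let $\omega$ be its spectral
measure on $\{\pm1\}^\Gamma$. The spectral measures of the vectors $\pi(h_s)\xi$ are the translates of
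$\omega$ by the generators, so $\|s\omega-\omega\|\le2\varepsilon$ for $s\in S$. Choose a quasi-invariant
probability measure $\omega'\gg\omega$, and let $\eta=(d\omega/d\omega')^{1/2}$. In the Koopman
representation on $L^2(\omega')$ we have
\[
\|\gamma\eta-\eta\|^2\le\|\gamma\omega-\omega\|\le2\|\gamma\eta-\eta\|\qquad(\gamma\in\Gamma).
\]
So \eqref{eq:T} gives $\|\gamma\omega-\omega\|\le2C\sqrt{2\varepsilon}$ for all $\gamma$. Therefore
\[
\langle\pi(t_z)\xi,\xi\rangle\ge1-\varepsilon-2C\sqrt{2\varepsilon}\qquad\text{for all }z\in\Gamma.
\]
When $\varepsilon$ is small, this coefficient does not vanish at infinity.
\end{proof}

\section{Colourings of spheres and finite types}\label{sec:col}

From now on $\Gamma$ is an infinite hyperbolic group with $\dim\partial\Gamma\le1$. Spheres are centred
at the identity. The \emph{$r$-components} of a subset of $\Gamma$ are the classes of the equivalence
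relation on it generated by $d(x,y)\le r$.

\begin{prop}\label{prp:colour}
For each $r\ge1$ there are a constant $D$ and a regular function $\chi:\Gamma\to\{1,2\}$ such that, in
each sphere, the $r$-components of each colour have diameter at most $D$.
\end{prop}

To prove the proposition, we first need a regular way of distinguishing nearby points.

\begin{lemma}\label{lem:proper}
There is a regular function $\lambda:\Gamma\to\{1,\dots,N\}$ such that $\lambda(x)\ne\lambda(y)$
whenever $|x|=|y|$ and $0<d(x,y)\le\delta$.
\end{lemma}
\begin{proof}
Call such points adjacent, and let $N$ be the cardinality of a ball of radius $\delta$. Colour the
spheres of radius less than $2\delta$ properly in any way. For $|x|\ge2\delta$ put
$x'=x(|x|-2\delta)$. By \eqref{eq:thin}, the map $x\mapsto x'$ sends points at graph distance at most two
to points at graph distance at most one.

Suppose that $\lambda$ is defined on the smaller spheres. Then adjacent points have different labels
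$(\lambda(x'),(x')^{-1}x)$, and these labels lie in a fixed set of size $M$, say. Run through the labels
in a fixed order, and give each point the least colour not yet used on a neighbour. This defines
$\lambda$ on the next sphere, and $\lambda(x)$ depends only on the labelled graph ball of radius $M$
about $x$.

Let $F(x)$ be the restriction of $\lambda$ to the graph ball of radius $M$ about $x$, translated by
$x^{-1}$. The ball of radius $2M$ about $x$ maps into the ball of radius $M$ about $x'$. So $F(x)$ is
determined by $F(x')$ and by the elements $x^{-1}y$ and $x^{-1}y'$ for $y$ in the former ball. These
elements form a regular function of $x$. Hence an automaton which remembers the last $2\delta$ values
of $F$ computes $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:colour}]
We first ignore regularity. For each $z$ choose $\xi_z\in\partial\Gamma$ whose Gromov product
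$(z|\xi_z)$ is within a uniform constant of $|z|$. If $|z|=|w|=k$, then $\min\{k,(\xi_z|\xi_w)\}$ is
within a uniform constant of $k-d(z,w)/2$. Let $b$ be the parameter of the visual metric. For large
$k$, apply Theorem~\ref{thm:BL} with $t$ a suitable constant multiple of $b^{r/2-k}$, and colour $z$
according to a family covering $\xi_z$. The $r$-components of each colour then have diameter bounded
by some $D(r)$ independent of $k$. Increasing $D(r)$ takes care of the remaining spheres.

Put $E_0=0$, and for $1\le t\le N$ put $r_t=E_{t-1}+2r$ and $E_t=D(r_t)+2r_t$. Fix an integer
$k\ge r_N$. For $u\in\Gamma$, call $P_u=\{z:|z|=|u|+k,\ z(|u|)=u\}$ a piece of class $\lambda(u)$. By
\eqref{eq:thin} and Lemma~\ref{lem:proper}, distinct pieces of the same class in one sphere are more
than $k$ apart. Colour each piece $P_u$ of class $t$ so that the $r_t$-components of each colour have
diameter at most $D(r_t)$, using a colouring of $u^{-1}P_u$ which depends only on this set and on $t$.
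Give the points with $|z|<k$ colour $1$. The resulting function $\chi$ is regular.

We claim that the monochromatic $r$-components in the union of the pieces of class at most $t$ in a
sphere have diameter at most $E_t$. Consider a monochromatic sequence in this union with steps of
length at most $r$. By induction, each stretch which avoids class $t$ has diameter at most $E_{t-1}$.
So consecutive terms of class $t$ are within $r_t$ of each other, and all of them lie in one
$r_t$-component of one piece. The claim follows, and we take $D=\max\{E_N,2k\}$.
\end{proof}

Fix $\chi$ and $D\ge40\delta$ as in the proposition for $r=40\delta$, and put $L=20D$. Let $S_j$ be the
sphere of radius $jL$. For $z\in\Gamma$ put $m(z)=\lfloor|z|/L\rfloor$, and put $z_j=z(jL)$ for
$j\le m(z)$. We use two cases of \eqref{eq:thin} repeatedly:
\begin{align}
d(z_j,w_j)\le L\quad&\Longrightarrow\quad d(z_l,w_l)\le\delta\ \text{ for }l<j,\label{eq:contract}\\
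d(z,w)\le1\quad&\Longrightarrow\quad d(z_l,w_l)\le\delta\ \text{ for }l\le m(z),m(w).\label{eq:nbr}
\end{align}

A \emph{cluster} of level $j$ is a $40\delta$-component $K$ of one colour in $S_j$. Its \emph{centre}
$\dot K$ is its shortlex-least element. For $x\in S_j$, let $d_i(x)\in[0,\infty]$ be the distance from $x$
to the points of colour $i$ in $S_j$. At most one cluster of each colour and of level $j$ comes within
$20\delta$ of $x$. For $i=1,2$ and $j\ge1$, define $p_i:S_j\to S_{j-1}$ by
\[
p_i(x)=\begin{cases}
\dot K_{j-1}&\text{if $K\subseteq S_j$ is a cluster of colour $i$ and }d(x,K)\le20\delta,\\
x_{j-1}&\text{if }d_i(x)>20\delta.
\end{cases}
\]
For $z\in\Gamma$, put $z^i_{m(z)}=z_{m(z)}$ and $z^i_{j-1}=p_i(z^i_j)$.

\begin{lemma}\label{lem:chains}
Let $i\in\{1,2\}$ and $j\le m(z),m(w)$.
\begin{enumerate}
\item We have $d(z^i_j,z_j)\le\delta$.
\item\label{it:merge} If $d(z_j,w_j)\le\delta$ and $d_i(z_j)\le18\delta$, then $z^i_l=w^i_l$ for all
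$l<j$.
\item\label{it:reg} The relation ``$y=z^i_l$ for some $l$'' between $y$ and $z$ is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:contract} by downward induction, since $D+21\delta\le L$.
In the second, $z^i_j$ and $w^i_j$ are within $20\delta$ of the same cluster of colour $i$, so they have
the same image under $p_i$. For the third, an automaton reading $z$ can guess the offsets
$z_l^{-1}z^i_l$, which have length at most $\delta$. It can check consecutive guesses, because
$x\mapsto x^{-1}p_i(xh)$ is regular for each fixed $h$.
\end{proof}

The finite-valued functions introduced in the next two sections all have first-order definitions in
terms of $\chi$, the relations in Lemma~\ref{lem:chains}(\ref{it:reg}) and previously defined regular
functions; a level $j$ is represented by an element of $S_j$. So they are regular, and the following
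lemma applies to them. For $x\in S_j$, let
\[
W(x)=\{z:m(z)\ge j,\ d(z_j,x)\le5D\}.
\]

\begin{lemma}\label{lem:types}
For each regular function $f$ there is a regular function $\tau$ with the following property. Suppose
that $x\in S_j$ and $y\in S_{j'}$ satisfy $\tau(x)=\tau(y)$, and put $g=yx^{-1}$. Then $j=0$ if and only
if $j'=0$, and $gW(x)=W(y)$. Moreover, let $z\in W(x)$ and $0\le k\le m(z)-j$.
\begin{enumerate}
\item We have $m(gz)-j'=m(z)-j$ and $f(gz)=f(z)$. Also $(gz)_{j'+k}=gz_{j+k}$ and
$(gz)^i_{j'+k}=gz^i_{j+k}$.
\item If $K$ is a cluster of level $j+k$ within $20\delta$ of $z_{j+k}$, then $gK$ is a cluster of the
same colour with centre $g\dot K$, and $f(g\dot K)=f(\dot K)$. If $k\ge1$, then also
$\tau(g\dot K)=\tau(\dot K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enlarge $f$ so that $f(v)$ records $\chi(v)$ and whether $v=1$. For $v\in S_l$, let it also record the
elements $v^{-1}p_i(v)$, and $v^{-1}K$ and $v^{-1}\dot K$ for the clusters of level $l$ within
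$20\delta$ of $v$. Choose a deterministic automaton recognising the normal forms whose state
$\sigma(v)$ after reading $v$ determines $f(v)$. Put
\[
\tau(x)=\{(h,\sigma(xh)):|h|\le10D,\ |xh|=|x|\}.
\]

Let $W^+(x)$ be defined like $W(x)$, with $10D$ in place of $5D$. The normal form of $v\in W^+(x)$ is that
of some $xh$ followed by a word $u$. Since $\sigma(xh)=\sigma(yh)$, the normal form of $gv$ is that of $yh$
followed by $u$, and $\sigma(gv)=\sigma(v)$. Thus $g$ is a bijection from $W^+(x)$ to $W^+(y)$ which
preserves $\sigma$, relative lengths and prefixes. By \eqref{eq:contract}, the points $z^i_{j+k}$ and
the clusters $K$ in the statement lie in $W^+(x)$. When $k\ge1$, so do all points of $S_{j+k}$ within
$10D$ of $\dot K$. The same holds for $gz$ and $y$, and the assertions follow.
\end{proof}

\section{Two coordinates and the Haagerup property}\label{sec:two}

\begin{theorem}\label{thm:haagerup}
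The group $nV$ does not have the Haagerup property for any $n\ge2$.
\end{theorem}

To prove the theorem, we construct an encoding of $\Gamma$ in $\Lambda_2$, using one coordinate for each
colour. For a cluster $K$ of colour $i$ and level $j$, let
\[
B(K)=\{z:m(z)\ge j,\ d(z^i_j,K)\le10\delta\},\qquad B^\circ(K)=\{z\in B(K):m(z)>j\}.
\]
Then $B(K)\subseteq W(\dot K)$, and $z\in B(K)$ whenever $z_j\in K$. Let $\Kk_i(z)$ be the list of the
clusters $K$ of colour $i$ with $z\in B(K)$, in order of decreasing level. It has at most one entry of
each level.

\begin{lemma}\label{lem:lists}
If $w=zs$ with $s\in S$, then $\Kk_i(w)$ is obtained from $\Kk_i(z)$ by deleting at most two entries from
the front and then inserting at most two new entries at the front.
\end{lemma}
\begin{proof}
At most one entry of the two lists has level greater than $\min\{m(z),m(w)\}$. Let $l$ be the highest
remaining level at which either list has an entry, if there is one. By \eqref{eq:nbr} we have
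$d_i(z_l)\le12\delta$. So Lemma~\ref{lem:chains}(\ref{it:merge}) shows that the lists agree below
level~$l$.
\end{proof}

An inserted cluster may have level far below $m(z)$, so we must arrange that enough about it can be
read from the front of the lists. Let $K$ have colour $i$ and level $j\ge1$. If there is a cluster
$K^-$ of colour $i$ and level $j-1$ within $10\delta$ of $\dot K_{j-1}$, we call it the \emph{parent} of
$K$. In that case $B(K)\subseteq B(K^-)$, because $z^i_{j-1}=\dot K_{j-1}$ for $z\in B(K)$. So $K^-$
immediately follows $K$ in every list containing $K$. All other clusters, including the cluster
$\{1\}$ of level $0$, are \emph{orphans}.

\begin{lemma}\label{lem:orphan}
Let $K$ be an orphan of level $j$, let $z\in B^\circ(K)$, and let $w=zs$. Then every orphan inserted in
passing from $z$ to $w$ has level greater than $j$.
\end{lemma}
\begin{proof}
This is clear for $j=0$, since $B(\{1\})=\Gamma$. So let $j\ge1$, and let $i$ be the colour of $K$. Since
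$d_i(z_j)\le11\delta$, the lists of colour $i$ agree below level $j$. The only possible entry of level
$j$ in $\Kk_i(w)$ is $K$, which is already in $\Kk_i(z)$.

The point $y=\dot K_{j-1}$ has colour $3-i$. By \eqref{eq:contract}, both $z_{j-1}$ and $w_{j-1}$ are
within $\delta$ of $y$. So the lists of colour $3-i$ both contain the cluster of $y$, and by
Lemma~\ref{lem:chains}(\ref{it:merge}) they agree below it. Finally, if $K'\in\Kk_{3-i}(w)$ has level $j$,
then $d(\dot K',\dot K)\le L$. Hence $\dot K'_{j-1}$ is within $\delta$ of $y$, and $K'$ has a parent.
\end{proof}

Define the \emph{state} $q(z)$ as follows. If $m(z)=0$, let $q(z)=z$. Otherwise let $K$ be the cluster
containing $z_{m(z)-1}$. Then $z\in B^\circ(K)$, and $K$ is the first or second entry of its list. Let
$q(z)$ be the triple consisting of the colour of $K$, its place in the list, and $\dot K^{-1}z$.

Let $I_0(z,s)$ record $q(zs)$ and, for each colour, the number of deletions and the sequence of
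insertions in Lemma~\ref{lem:lists}. An inserted cluster $K$ with a parent is described by the element
$(\dot K^-)^{-1}\dot K$, and an inserted orphan by a blank. Let $\tau$ be given by
Lemma~\ref{lem:types} for a regular function which records $I_0(z,\cdot)$ and whether $z$ is the centre
of an orphan. Define $I(z,s)$ by filling the blank for each inserted orphan $K$ with $\tau(\dot K)$. The
\emph{record} $\rho(K)$ of a cluster consists of $\tau(\dot K)$ and the function
\[
(u,s)\longmapsto I(\dot Ku,s),\qquad u\in\dot K^{-1}B^\circ(K),\ s\in S.
\]

\begin{lemma}\label{lem:records}
There are only finitely many records. If $K$ has a parent, then $\rho(K)$ is determined by $\rho(K^-)$
and $(\dot K^-)^{-1}\dot K$. Among orphans, $\rho(K)$ is determined by $\tau(\dot K)$.
\end{lemma}
\begin{proof}
The function $z\mapsto(\tau(z),I(z,\cdot))$ is regular. A second application of Lemma~\ref{lem:types}, to
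this function, gives a finite-valued function of $\dot K$ which determines $\rho(K)$.

Suppose that $K$ has a parent. By Lemma~\ref{lem:types}, the value $\tau(\dot K^-)$ and the element
$(\dot K^-)^{-1}\dot K$ determine $\tau(\dot K)$, and hence $\dot K^{-1}B^\circ(K)$. The rest of $\rho(K)$ is
obtained by restriction, since $B^\circ(K)\subseteq B^\circ(K^-)$.

Now let $K$ and $K'$ be orphans with $\tau(\dot K)=\tau(\dot K')$, and put $g=\dot K'\dot K^{-1}$. Then
$gB^\circ(K)=B^\circ(K')$. For $z\in B^\circ(K)$ we have $I_0(gz,s)=I_0(z,s)$, and $zs\in W(\dot K)$. By
Lemma~\ref{lem:orphan}, the blanks in $I_0(z,s)$ and $I_0(gz,s)$ belong to clusters of higher level than
$K$ and $K'$ respectively. By Lemma~\ref{lem:types}, the map $g$ matches these clusters and preserves
$\tau$ at their centres. So $I(gz,s)=I(z,s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:haagerup}]
Represent the states, the records and an end marker by distinct binary words of one length. Let the
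first coordinate of $\mu_z$ consist of $q(z)$, the records of the entries of $\Kk_1(z)$, and the marker.
Let the second consist of the records of the entries of $\Kk_2(z)$ and the marker.

Let $\beta$ be the initial segment of $\mu_z$ containing the state and the first three records in each
coordinate, or everything through the marker where there are fewer than three. There are finitely many
such $\beta$, and their cylinders are disjoint. If $m(z)=0$, then $\beta$ determines $z$. Otherwise the
state points to a record in $\beta$ and to an argument $u$, and so determines $I(z,s)$. This gives the
new state and the deletions. By Lemma~\ref{lem:records} it also gives the inserted records, working
from lower levels to higher ones: the parent of an inserted cluster is either inserted itself or is
the first surviving entry. So $\mu_{zs}$ is obtained by replacing $\beta$ with a path which depends only
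on $\beta$ and $s$.

If $Z(\mu_z)$ meets $Z(\mu_w)$, then $\mu_z=\mu_w$ because of the markers. The previous paragraph then
gives $\mu_{z\gamma}=\mu_{w\gamma}$ for all $\gamma$. Taking $\gamma=z^{-1}$ yields $q(wz^{-1})=q(1)$, so
$w=z$. Thus $z\mapsto\mu_z$ is an encoding.

Now take $\Gamma$ to be an infinite hyperbolic Kazhdan group with one-dimensional boundary. By
Proposition~\ref{prp:enc}(\ref{it:T}), the group $2V$ does not have the Haagerup property, and it is a
subgroup of $nV$ for all $n\ge2$.
\end{proof}

\section{Three coordinates and the embedding theorem}

\begin{theorem}\label{thm:embed}
Let $\Gamma$ be an infinite hyperbolic group with $\dim\partial\Gamma\le1$. Then $\Gamma$ embeds in $3V$,
and the transformation groupoid of the resulting action on $X_3$ is an open subgroupoid of $\Gg_3$.
\end{theorem}

The encoding of Section~\ref{sec:two} stores some information twice, and it is not complete. With a
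third coordinate we can store everything once, and move it between two coordinates while the other is
in use.

For $j\le m(z)$ and $i=1,2$, let $K_i$ be the cluster of colour $i$ and level $j$ within $10\delta$ of
$z^{3-i}_j$, or $\emptyset$ if there is none. Notice the change of superscript from
Section~\ref{sec:two}. The cluster of $z_j$ is one of $K_1$ and $K_2$. The \emph{tile} $T_j(z)$ is the set
of all $w$ with $m(w)\ge j$ which give the same pair $(K_1,K_2)$. We regard its level $j$ and its
\emph{name} $(K_1,K_2)$ as part of the tile. A tile has \emph{colour} $i$ if $K_{3-i}=\emptyset$, and is
\emph{neutral} if both clusters are nonempty. The centre $\dot T$ of a tile $T$ is the centre of the
first nonempty cluster in its name. Thus $T\subseteq W(\dot T)$. The only tile of level $0$ is $\Gamma$.

\begin{lemma}\label{lem:close}
Let $k\le m(z),m(w)$, and suppose that $d(z_l,w_l)\le\delta$ for all $l\le k$. Then $T_l(z)\ne T_l(w)$ for
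at most one $l\le k$. If $l$ is such a level and $i=\chi(z_l)$, then one of the two tiles is neutral and
the other has colour $i$. Moreover $z^i_l\ne w^i_l$ and $d_{3-i}(z_l)\le12\delta$.
\end{lemma}
\begin{proof}
Suppose that $T_l(z)\ne T_l(w)$. The points $z^1_l,z^2_l,w^1_l,w^2_l$ are within $2\delta$ of $z_l$. So both
names have the cluster of $z_l$ as their $i$th entry. The other entry is either empty or the unique
cluster of colour $3-i$ within $12\delta$ of $z_l$, and both possibilities must occur. This proves the
last two sentences. Since both colours occur within $12\delta$ of $z_l$,
Lemma~\ref{lem:chains}(\ref{it:merge}) shows that $z$ and $w$ lie in the same tiles at all levels below
$l$. Hence $l$ is unique.
\end{proof}

\begin{lemma}\label{lem:split}
Let $T$ be a tile of level $j$. There is at most one level $l<j$ at which $T$ meets more than one tile.
If there is one, then $l\ge1$, the tile $T$ has a colour $a$, and $T$ meets exactly two tiles of level
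$l$. One of these is neutral and the other has colour $3-a$.
\end{lemma}
\begin{proof}
For $z,w\in T$ we have $d(z_j,w_j)\le D+22\delta\le L$, so Lemma~\ref{lem:close} applies with $k=j-1$.
Take $l<j$ maximal such that $T_l(z)\ne T_l(w)$ for some $z,w\in T$, and let $i=\chi(z_l)$. The proof of
that lemma shows that each element of $T$ lies in one of these two tiles, and lies in the same tiles as
$z$ below level $l$. Suppose that the $i$th entry of the name of $T$ is nonempty. Then $z^i_j$ and $w^i_j$
are both within $12\delta$ of it, so $p_i(z^i_j)=p_i(w^i_j)$. This contradicts $z^i_l\ne w^i_l$. So $T$ has
colour $a=3-i$.
\end{proof}

In the situation of the lemma we say that $T$ is \emph{split} at level $l$. Its two \emph{sides} are its
intersections with the neutral and the coloured tile of level $l$. It is contained in one tile of each
level from $l+1$ to $j$, and these are all split at level $l$. We write $T^*$ for the one of level $l+1$.
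We call $T$ a \emph{base} if $T=T^*$, and \emph{long} if $j\ge l+2$. Put
\[
\kappa(T)=\begin{cases}\text{the colour of }T&\text{if $T$ is long,}\\3&\text{otherwise.}\end{cases}
\]
Lemma~\ref{lem:split} has the following consequence, on which the construction rests.
\begin{equation}\label{eq:free}
\parbox{0.85\textwidth}{Let $T$ have level $j$ and colour $a$, and be split at level $l$. For $z\in T$, we
have $\kappa(T_k(z))=a$ if $l+2\le k\le j$, and $\kappa(T_k(z))\ne a$ if $k=l$ or $k=l+1$.}
\end{equation}

A \emph{cell} is an unsplit tile or a side of a split tile. The cell $Q_j(z)$ of level $j$ containing $z$
equals $\bigcap_{l\le j}T_l(z)$. So each cell of level $j\ge1$ lies in a unique cell of level $j-1$, and the
cells form a tree with root $\Gamma$.

For $x\in S_j$, let $f(x)$ list the tiles of level $j$ with centre $x$. For each such $T$, it records the
name of $T$ translated by $x^{-1}$, and whether $T$ is unsplit, a base or long. If $T$ is split, it also
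records the side of $z\in T$ as a function of $(x^{-1}z^1_j,x^{-1}z^2_j)$. Let $\tau$ now be the function
which Lemma~\ref{lem:types} provides for this $f$. Let $\theta(T)$ consist of $\tau(\dot T)$ and the name
of $T$ translated by $\dot T^{-1}$. The \emph{type} of $T$ is $\theta(T)$ if $T$ is unsplit, and
$(\theta(T),\theta(T^*))$ if it is split. The type of a cell is the type of its tile, together with its side
if the tile is split. There are finitely many types. The type of $T$ determines $\kappa(T)$ and, if $T$ is
split, the type of $T^*$. No other cell has the type of the root.

\begin{lemma}\label{lem:markov}
Let $T$ and $T'$ be tiles of the same type, of levels $j$ and $j'$, and put $g=\dot T'\dot T^{-1}$. Then
$gT=T'$. For $z\in T$ we have $m(gz)-j'=m(z)-j$. For $0\le k\le m(z)-j$, the map $g$ carries the centre of
$T_{j+k}(z)$ to that of $T_{j'+k}(gz)$, and the cells $Q_{j+k}(z)$ and $Q_{j'+k}(gz)$ have the same type.
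\end{lemma}
\begin{proof}
By Lemma~\ref{lem:types}, the map $g$ carries the names and centres of the tiles $T_{j+k}(z)$ to those of the
tiles $T_{j'+k}(gz)$. It also preserves $\theta$, the sides, and the property of being unsplit, a base or
long. It remains to compare $\theta(R^*)$ for a split tile $R=T_{j+k}(z)$. The tile $R^*$ is the first base
in the sequence $T_{j+k}(z),T_{j+k-1}(z),\dots$. If its level is at least $j$, we have already dealt with
it. Otherwise $R^*=T^*$, and $\theta(T^*)$ is part of the type of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
By Proposition~\ref{prp:enc}(\ref{it:complete}), it suffices to construct a complete encoding in
$\Lambda_3$.

\textbf{The paths.} Let $Q$ be a cell of level $j\ge1$, let $Q^-$ be the cell of level $j-1$ containing it,
and let $T$ and $T^-$ be their tiles. The \emph{label} of $Q$ consists of the type of $Q^-$ and the element
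$(\dot T^-)^{-1}\dot T$. For each cell type $t$ other than that of the root, let $E(t)$ be the finite set
of labels of cells of type $t$. Choose a complete prefix code for $E(t)$; that is, assign binary words to
its elements so that their cylinders partition $\{0,1\}^\NN$. A singleton receives the empty word.

If $T$ is long, then both sides of $T$ have the same $T^-$, and $Q^-$ is on the same side as $Q$. So
forgetting the side identifies the sets $E(t)$ for the two cell types belonging to a long tile type. We
use the same code for both. Thus \emph{the two sides of a long tile have the same code word}.

The \emph{state} of $z$ now consists of the type of $Q_{m(z)}(z)$ and the element $\dot T^{-1}z$, where
$T=T_{m(z)}(z)$. Choose a complete prefix code for the finite set of states. To form $\mu_z$, write the
word for the state of $z$ in the first coordinate. Then, for $j=m(z),\dots,1$ in turn, append the word for
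the label of $Q_j(z)$ to coordinate $\kappa(T_j(z))$.

\textbf{Disjointness and density.} A \emph{trail} is a state followed by a finite sequence of labels, each
belonging to $E(t)$ for the type $t$ specified by the previous term. It is \emph{finished} if its last term
specifies the type of the root. Each $z$ has a finished trail. This trail determines $z$, since we can
recover the cells $Q_j(z)$ successively from the root.

Conversely, every trail is an initial part of the trail of some element. Indeed, suppose that $z$ realises
a trail ending at a cell $Q$ of type $t$, and let $e\in E(t)$ be the label of a cell $Q'$ of type $t$. By
Lemma~\ref{lem:markov}, translating $z$ from $Q$ to $Q'$ realises the same trail followed by $e$. In
particular, every trail can be finished, and every finished trail belongs to an element.

A point of $X_3$ can be decoded in exactly one way: read a state, and then repeatedly read a word from
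the code and the coordinate prescribed by the current type. The process finishes with the trail of $z$
precisely when the point lies in $Z(\mu_z)$. So these cylinders are disjoint.

Given a cylinder $Z(\nu)$, build a trail as follows. Start with a state whose word is compatible with
$\nu$. Whenever the next coordinate to be read contains unread letters of $\nu$ and there is more than one
label to choose from, choose a label whose word is compatible with $\nu$. This is possible because the
codes are complete. At all other steps, follow a shortest route to a finished trail. Each step of the
first kind uses up a letter of $\nu$, so the process terminates. It produces $z$ with
$Z(\mu_z)\cap Z(\nu)\ne\emptyset$. This proves density.

\textbf{Multiplication by a generator.} Fix $s\in S$, and put $w=zs$ and $m=m(z)$. We shall read a
bounded number of words from the fronts of the coordinates of $\mu_z$. Each is read from a code and a
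coordinate determined by what has already been read. So the resulting initial segments $\beta$ are finite
in number and have disjoint cylinders. We must show that $\mu_w$ arises by replacing $\beta$ with a path
determined by $\beta$.

Read the state and the first two labels, stopping if we reach the root. If we do reach it, then we know
$z$ and there is nothing to prove. Otherwise we know the types of $Q_{m-1}(z)$ and $Q_{m-2}(z)$, and the
position of $z$ relative to the centres of their tiles. By Lemma~\ref{lem:markov}, this determines whether
$w\in T_{m-2}(z)$. If so, put $j=m-2$. If not, put $j=m-1$; then $w\in T_j(z)$ by \eqref{eq:nbr} and
Lemma~\ref{lem:close}. In either case put $T=T_j(z)$. Lemma~\ref{lem:markov} determines the state of $w$,
the type of $Q_j(w)$, and the words and coordinates used for the cells of $w$ above level $j$.

If $Q_j(w)=Q_j(z)$, then $j=m-2$ and all the remaining words of $\mu_z$ and $\mu_w$ agree, so we are done.

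Otherwise $T$ has a colour $a$ and is split at some level $l\ge1$, and $z$ and $w$ are on opposite sides.
The cells of $z$ and $w$ of levels below $l$ coincide. Those of levels from $l+2$ to $j$ are opposite sides
of long tiles, so they have the same words, and by \eqref{eq:free} these words lie in coordinate $a$. Again
by \eqref{eq:free}, the words of levels $l+1$ and $l$ lie in the other two coordinates, both for $z$ and for
$w$. In those coordinates they therefore come directly after the words of level greater than $j$.

The type of $T$ gives the type of $T^*$, and we know the side of $z$. So we know the type of $Q_{l+1}(z)$, and
we can read its label from the third coordinate. (If $j=m-1$, then $l+1=j$ and we have read it already.)
This gives the type of $Q_l(z)$, whose label we read next. We now know the type of the common cell
$Q_{l-1}(z)=Q_{l-1}(w)$, and the position of $T^*$ relative to the centre of its tile. The cell
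$Q_{l+1}(w)$ is the side of $T^*$ not containing $z$. So Lemma~\ref{lem:markov}, applied to $T_{l-1}(z)$,
determines the types and labels of $Q_{l+1}(w)$ and $Q_l(w)$, and hence their words and coordinates. All
the unread words are common to $\mu_z$ and $\mu_w$, in the same coordinates and in the same order. This
verifies Definition~\ref{dfn:enc}.
\end{proof}

\begin{cor}
For $n\ge3$, the group $nV$ contains every torsion-free hyperbolic group of cohomological dimension two.
In particular, it contains infinite Kazhdan groups. Each of these hyperbolic groups has an amenable
action on $X_3$ by elements of $3V$.
\end{cor}
\begin{proof}
Such groups have one-dimensional boundary \cite{BM}, so Theorem~\ref{thm:embed} applies. The groupoid
$\Gg_3$ is amenable by \cite[Corollary~4.3]{RSWY}, and amenability passes to open subgroupoids.
\end{proof}

\begin{rmk}
The hypothesis on $\partial\Gamma$ enters the proof of Theorem~\ref{thm:embed} through the fact that a tile
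is split at no more than one level. This is what allows the type of $T$ to contain the whole type of
$T^*$. In higher dimensions $T^*$ could also be split at a lower level, and the same recipe need not give
finitely many types.
\end{rmk}

\end{document}
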